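\documentclass[leqno,12pt]{article}
\usepackage{amsthm,amsfonts,amssymb,amsmath,enumerate}
\usepackage{fullpage}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\BC}{\mathbb C}
\newcommand{\BF}{\mathbb F}
\newcommand{\BG}{\mathbb G}
\newcommand{\BP}{\mathbb P}
\newcommand{\BQ}{\mathbb Q}
\newcommand{\BZ}{\mathbb Z}
\newcommand{\CH}{\mathcal H}
\newcommand{\CL}{\mathcal L}
\newcommand{\CM}{\mathcal M}
\newcommand{\CR}{\mathcal R}
\newcommand{\fp}{\mathfrak p}
\newcommand{\ee}{\mathbf e}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\ov}{\overline}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{subsection}

\begin{document}

\title{Twisted Divisors, Twisted Products and\\ Split Reduction Problem}
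\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give a criterion for an abelian surface over $\BQ$ to be isogenous over $\BF_p$ to a product of two elliptic curves for infinitely many primes $p$. Achter and Howe have conjectured this for generic surfaces; earlier theorems provide the isogeny only over $\ov\BF_p$. The criterion is satisfied by a positive proportion of the genus two curves in a family dominating the moduli space. The proof evaluates, at the given surface, the Borcherds product of a combination of Humbert surfaces twisted by the character of $\BQ(\sqrt{-3})$. A congruence with numbers of representations by two squares shows that the value is not a root of unity.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $A$ be a principally polarized abelian surface over $\BQ$. We say that $A$ has {\em split reduction} at a good prime $p$ if its reduction $A_p$ is isogenous over $\BF_p$ to a product of elliptic curves. We call $A$ {\em generic} if $\End(A_{\ov\BQ})=\BZ$. For generic $A$, Achter and Howe \cite[Conjecture 1.1]{AH} predict that the number of primes $p\le x$ of split reduction is asymptotic to a positive multiple of $\sqrt x/\log x$. The split reduction problem is to show that there are infinitely many such primes.

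These primes have density zero by Chavdarov \cite{Chv}, and upper bounds for their number were found by Achter \cite{Ac}, Zywina \cite{Zy} and Wang \cite{W1}. Existence theorems of this type begin with the work of Elkies \cite{El} on supersingular primes and of Charles \cite{Cha} on pairs of elliptic curves. Recently Wang \cite{W2} has obtained, for certain elliptic curves, infinitely many primes with a given Frobenius field. In dimension two, $A_p$ is known to split {\em over $\ov\BF_p$} for infinitely many $p$. This was proved by Shankar--Tang \cite{ST} under real multiplication, by Shankar--Shankar--Tang--Tayou \cite{SSTT} under potentially good reduction, and by Tayou \cite{Tay} in general.

Those theorems do not control the field of definition of the splitting. For example, $A_p$ splits over $\BF_{p^2}$ whenever its Frobenius has trace zero, but it is then usually simple over $\BF_p$. The distinction disappears over a number field on which $A[3]$ is rational \cite{Si}, but such a field contains $\sqrt{-3}$, and the primes obtained there might all have even degree. As far as we know, no generic surface over $\BQ$ has been shown to have infinitely many primes of split reduction. We will construct a Zariski dense set of such surfaces.

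To state the results, write the characteristic polynomial of Frobenius at a good prime as
$$X^4+a_1X^3+a_2X^2+pa_1X+p^2=(X^2-\beta_pX+p)(X^2-\beta_p'X+p),$$
and put
$$\delta_p:=(\beta_p-\beta_p')^2=a_1^2-4a_2+8p.$$
If $A$ has split totally toric reduction at a prime $\ell$, then over $\BQ_\ell$ it is, with its polarization, the quotient of $\BG_m^2$ by the columns of a symmetric matrix $(q_{ij})$ with entries in $\BQ_\ell^\times$. We say that $A$ is of {\em Tate type} at $\ell$ if, in a suitable basis,
$$q_{12}\in 1+\ell\BZ_\ell,\qquad q_{22}/q_{11}\in 1+\ell\BZ_\ell .$$
This is an open condition, satisfied by the square of a Tate curve.

\begin{thm}\label{main}
Let $A$ be a principally polarized abelian surface over $\BQ$. Assume that
\begin{enumerate}[(a)]
\item $A[3]\simeq(\BZ/3\BZ)^2\times\mu_3^2$;
\item $A$ is of Tate type at some prime $\ell\equiv2\pmod 3$ with $\ell\ge5$;
\item the reduction of $A$ has toric rank at most one at every prime $p\equiv1\pmod3$.
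\end{enumerate}
Let $D$ be a positive integer which is a sum of two squares, for instance $D=1$. Then there are infinitely many primes $p\equiv1\pmod3$ such that $\delta_p/D$ is the square of a rational number, possibly zero.
\end{thm}

Calegari--Chidambaram--Roberts \cite{CCR} parametrize the genus two curves with a rational Weierstrass point whose Jacobians satisfy (a). They are the smooth curves
$$C_z:\quad y^2=x^5+I_{12}(z)x^3+I_{18}(z)x^2+I_{24}(z)x+I_{30}(z),\qquad z\in\BZ^4,$$
where $I_j$ is a certain integral form of degree $j$; see Theorem \ref{ccr}.

\begin{thm}\label{density}
The set of $z\in\BZ^4$ for which the Jacobian of $C_z$ is generic and satisfies (a), (b) and (c) has positive lower density.
\end{thm}

The proof of Theorem \ref{main} takes place in $k=\BQ(\zeta)$, where $\zeta=e^{2\pi i/3}$. We construct a rational function $\Psi$ on the moduli space whose divisor consists of Humbert surfaces and changes sign under $\Gal(k/\BQ)$. The number $\Psi(A)$ has norm one, so only primes $p\equiv1\pmod3$ occur in its factorization. As in the Euclidean argument of Elkies \cite{El}, the divisor is chosen to avoid a given finite set of primes (Proposition \ref{avoid}). It remains to see that $\Psi(A)$ is not a root of unity, which we do by an $\ell$-adic congruence (Theorem \ref{product} and Proposition \ref{choice}). The function $\Psi$ is a Borcherds product \cite{Bo1}. Products twisted by a quadratic character were introduced by Zagier \cite{Za} and developed by Bruinier--Yang \cite{BY} and Bruinier--Ono \cite{BO}.

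\begin{remark}
We obtain neither the asymptotic formula of Achter and Howe nor infinitude for every generic surface; each of (a), (b) and (c) is used in the proof. If $D$ is not a square, the conclusion of Theorem \ref{main} says that either $\BQ(\beta_p)=\BQ(\sqrt D)$, or $A_p$ is isogenous over $\BF_p$ to the square of an elliptic curve. We do not separate these two cases.
\end{remark}

The case $D=1$ gives the application to split reduction.

\begin{cor}
For a set of $z\in\BZ^4$ of positive lower density, the Jacobian of $C_z$ is generic and is isogenous over $\BF_p$ to a product of two ordinary elliptic curves for infinitely many $p$. These Jacobians are Zariski dense in the moduli space of principally polarized abelian surfaces.
\end{cor}

\begin{proof}
Take $z$ as in Theorem \ref{density} and $p$ as in Theorem \ref{main} with $D=1$. Then $\beta_p$ and $\beta_p'$ are integers. Frobenius acts trivially on $A[3]$, so both are congruent to $2$ modulo $3$. Being non-zero and at most $2\sqrt p$ in absolute value, they are the traces of ordinary elliptic curves over $\BF_p$. Tate's theorem \cite{Ta} gives the isogeny. The last assertion holds because a set of positive lower density in $\BZ^4$ is Zariski dense, and the family $C_z$ dominates the moduli space.
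\end{proof}

\section{Twisted divisors and twisted products}

This section constructs the function $\Psi$. We write $\ee(x)=e^{2\pi ix}$.

\subsection{Twisted divisors and twisted products}

A {\em marking} of a principally polarized abelian surface is a symplectic isomorphism of its $3$-torsion with $(\BZ/3\BZ)^2\times\mu_3^2$. Let $\CM$ be the moduli scheme of marked surfaces over $\BZ[1/3]$. Then
$$\CM(\BC)=\Gamma(3)\backslash\CH_2,\qquad
\tau=\begin{pmatrix}\tau_1&\tau_2\\ \tau_2&\tau_3\end{pmatrix}
\longmapsto A_\tau=\BC^2/(\BZ^2+\tau\BZ^2),$$
where $\Gamma(3)\subset\Sp_4(\BZ)$ is the principal congruence subgroup and $\mu_3^2$ is marked by $\frac13\BZ^2$. In a smooth toroidal compactification of $\CM$ over $\BZ[1/3,\zeta]$, let $\CM'$ be the open subset where the universal semi-abelian scheme has toric rank at most one. The facts that we need about these spaces are collected in Theorem \ref{fc}.

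\subsubsection*{Twisted divisors}

For a principally polarized abelian surface $B$ over an algebraically closed field, let $L(B)$ be the group of self-adjoint endomorphisms of $B$ modulo $\BZ$. A self-adjoint endomorphism $s$ is killed by a monic quadratic polynomial whose square is its characteristic polynomial. The discriminant $\Delta(s)$ of this quadratic polynomial is a positive definite quadratic form on $L(B)$.

Over $\BC$ these lattices are described by Humbert's singular relations; see \cite{BW}. Let $L=\BZ^5$. For $s=(a,b,c,d,e)\in L$ put
$$\Delta(s)=b^2-4ac-4de,$$
$$H_s=\{\tau\in\CH_2:\ a\tau_1+b\tau_2+c\tau_3+d(\tau_2^2-\tau_1\tau_3)+e=0\}.$$
Then $L(A_\tau)=\{s\in L:\tau\in H_s\}$ as quadratic lattices. The endomorphism $s$ has the period $(0,1)\in\BZ^2$ as an eigenvector if and only if $c=d=0$. The group $\Sp_4(\BZ)$ acts on $(L,\Delta)$ compatibly with its action on the $H_s$, and $\Gamma(3)$ acts trivially on $L/3L$.

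Let $\chi$ be the quadratic character modulo $3$. For $m>0$ define the {\em twisted divisor}
$$Z(m):=\sum_{\substack{s\in L/\{\pm1\}\\ \Delta(s)=m}}w(s)H_s,\qquad w(s):=\chi\big((a+c)e\big).$$
It descends to $\CM(\BC)$. The map $\tau\mapsto-\ov\tau$ replaces $(a,b,c,d,e)$ by $(-a,-b,-c,d,e)$, so it takes $Z(m)$ to $-Z(m)$.

For a finitely supported sequence of integers $\nu=(\nu_m)_{m>0}$, put
$$Z(\nu):=\sum_m\nu_mZ(m),\qquad \xi(\nu):=\frac12\sum_m\nu_m\,r_2(m+1),$$
where $r_2(n)$ is the number of $(x,y)\in\BZ^2$ with $x^2+y^2=n$. Let $\CL$ be the lattice of holomorphic modular forms of weight $5/2$ on $\Gamma_1(144)$ with integral Fourier coefficients. We call $\nu$ {\em admissible} if it is supported on multiples of $36$ and
\begin{equation}\label{adm}
\sum_{m\text{ square}}\nu_m\,m=0,\qquad\quad
\sum_m\nu_m\,b(m)=0\quad\text{for all }\sum_m b(m)q^m\in\CL.
\end{equation}

\subsubsection*{Twisted products}

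Suppose that $A$ satisfies (a) and (b). Since $A[3]$ is unramified at $\ell$, the valuations of the periods $q_{ij}$ are divisible by $3$. Since $\ell\equiv2\pmod3$, each $q_{ij}$ then has a unique cube root $Q_{ij}\in\BQ_\ell$, and
\begin{equation}\label{periods}
Q_{11}\in\ell\BZ_\ell,\qquad Q_{22}/Q_{11}\in1+\ell\BZ_\ell,\qquad Q_{12}\in1+\ell\BZ_\ell.
\end{equation}
The columns of $(Q_{ij})$ and the subgroup $\mu_3^2\subset\BG_m^2$ give a marking of $A$ over $\BQ_\ell$. It is defined over $\BQ$, because Galois acts on $A[3]$ through $\Gal(k/\BQ)$ and $\ell$ is inert in $k$. We always use this marking to regard $A$ as a point of $\CM(\BQ)$.

\begin{thm}\label{product}
Let $\nu$ be admissible. There are an integer $h\ge1$ and a rational function $\Psi$ on $\CM_k$, with divisor $hZ(\nu)$, having the following properties.
\begin{enumerate}[(1)]
\item The conjugate of $\Psi$ under $\Gal(k/\BQ)$ is $\Psi^{-1}$.
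\item For every prime $\fp\nmid6$ of $k$, the divisor of $\Psi$ on $\CM'$ over $O_{k,\fp}$ is the Zariski closure of $hZ(\nu)$.
\item Let $A$ satisfy (a) and (b) and lie outside the support of $Z(\nu)$. If $\ell\nmid\xi(\nu)$, then $\Psi(A)$ is not a root of unity.
\end{enumerate}
\end{thm}

\subsection{Product expansions}

Let $N=\{s\in3L:\ b\text{ is even}\}$, with the quadratic form $-\Delta/12$. It is an even lattice of signature $(2,3)$, and its dual lattice is $L$. The group $\Gamma(3)$ acts trivially on $L/N$, since it acts trivially on $L/3L$ and $b\equiv\Delta(s)\pmod2$. We regard $w$ as an even function on $L/N$. Fix an admissible $\nu$.

\begin{lem}\label{input}
There is a unique weakly holomorphic form $F$ of weight $-1/2$ for the Weil representation of $N$ whose coefficients satisfy
$$c_F(0,\gamma)=0,\qquad c_F(-m/12,\gamma)=\nu_m\,w(\gamma)$$
for all $\gamma\in L/N$ and all $m>0$ with $m\equiv\Delta(\gamma)\pmod{12}$. Moreover, $h_0F$ has integral coefficients for some power $h_0$ of $6$.
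\end{lem}

\begin{proof}
If $(G_\gamma)$ is a holomorphic form of weight $5/2$ for the dual representation with integral coefficients, then $\sum_\gamma w(\gamma)G_\gamma(12z)$ belongs to $\CL$. Thus $F$ exists by \eqref{adm} and Theorem \ref{duality}. It is unique because its weight is negative. Multiplying by a power of the discriminant function and using Theorem \ref{duality}(2), we see that its coefficients are rational with bounded denominators.

Suppose that a prime $p\ge5$ divides a denominator. Multiply $F$ by a power of $p$ so that it becomes $p$-integral and non-zero modulo $p$. Its coefficients of non-positive index are then divisible by $p$. Let $f$ be a component which is non-zero modulo $p$, and let $f_1,\dots,f_t$ be its translates under the metaplectic group of $\mathrm{SL}_2(\BZ)$. They are linear combinations of the components with coefficients in $\BZ[1/6,\ee(1/24)]$. So their reductions at a prime above $p$ have positive order in $q$.

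The $i$-th elementary symmetric function of $f_1^{24},\dots,f_t^{24}$ has level one and weight $-12i$. Its product with the $i$-th power of the discriminant function is a polynomial in $j$ whose reduction has positive order in $q$, and hence is zero. Thus all the $f_i$ reduce to zero, a contradiction.
\end{proof}

Put
$$X=\ee(\tau_1/3),\qquad U=\ee((\tau_3-\tau_1)/3),\qquad V=\ee(\tau_2/3).$$
For $\lambda=(a,b,c)\in\BZ^3$ write
$$Q^\lambda=\ee\big((a\tau_1+b\tau_2+c\tau_3)/3\big)=X^{a+c}U^cV^b,\qquad
\epsilon(\lambda)=c_F\Big(\frac{4ac-b^2}{12},(a,b,c,0,1)\Big).$$
By the definition of $F$,
\begin{equation}\label{eps}
\epsilon(\lambda)=\begin{cases}\chi(a+c)\,\nu_{b^2-4ac}&\text{if }b^2>4ac,\\
0&\text{if }b^2=4ac.\end{cases}
\end{equation}
For each value of $a+c$, only finitely many $\epsilon(\lambda)$ are non-zero. For a ring $O$, let $\CR_O=O[U^{\pm1},V^{\pm1}][[X]]$. Then
$$\Pi:=\prod_{a+c>0}\left(\frac{1-\zeta Q^\lambda}{1-\ov\zeta Q^\lambda}\right)^{h_0\epsilon(\lambda)}
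\ \in\ 1+X\CR_{\BZ[\zeta]}.$$
Conjugating its coefficients takes $\Pi$ to $\Pi^{-1}$.

\begin{lem}\label{expansion}
There are an integer $h_1\ge1$ and a rational function $\Psi$ on $\CM_\BC$ with divisor $h_0h_1Z(\nu)$, which equals $\Pi^{h_1}$ when $|X|$ is small and $|U|,|V|$ are near $1$.
\end{lem}

\begin{proof}
We identify $\CH_2$ with the domain attached to $N$ by
$$\tau\longmapsto(\tau_3,\,-2\tau_2,\,\tau_1,\,1,\,\tau_2^2-\tau_1\tau_3).$$
The pairing of this isotropic vector with $s$ is one third of the left-hand side of the equation of $H_s$. Let $\Phi$ be the Borcherds product of $h_0F$ in Theorem \ref{borcherds}. It has weight zero and divisor $h_0Z(\nu)$. Its character on $\Gamma(3)$ has some finite order $h_1$, because $\Gamma(3)$ has finite abelianization.

Expand $\Phi$ at the cusp $z=(0,0,0,0,3)$, with $z'=(0,0,0,1,0)$. The factors are $1-\zeta^eQ^\lambda$ for $e\in\BZ/3\BZ$, and their exponents are coefficients of $h_0F$ at the classes $(a,b,c,0,e)$. The isometry $(a,b,c,d,e)\mapsto(a,b,c,-d,-e)$ changes the sign of $w$. By uniqueness it changes the sign of $F$. The exponents for $e=0,1,-1$ are therefore $0$, $h_0\epsilon(\lambda)$ and $-h_0\epsilon(\lambda)$. By \eqref{eps}, no wall passes through the identity matrix. In the chamber containing it, we get
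$$\Phi=C\cdot Q^\rho\cdot\Pi$$
for a constant $C\ne0$ and a real vector $\rho$.

The function $\Phi(\tau)\ov{\Phi(-\ov\tau)}$ has weight zero and trivial divisor, so it is constant by Koecher's principle. Its expansion is $|C|^2Q^{2\rho}$. Hence $\rho=0$, and we take $\Psi=(\Phi/C)^{h_1}$.
\end{proof}

\subsection{Proof of Theorem \ref{product}}

Take $\Psi$ as in Lemma \ref{expansion}, and put $h=h_0h_1$.

\subsubsection*{Proof of Theorem \ref{product}: part (1)}

Write $\Psi=f/g$, where $f$ and $g$ are holomorphic Siegel modular forms of level $3$ and of the same weight. Their Fourier expansions lie in $\CR_\BC$ and satisfy
\begin{equation}\label{fg}
f=g\,\Pi^{h_1}.
\end{equation}
This is a system of linear equations for $(f,g)$ with coefficients in $k$. By Theorem \ref{fc}(2), it has a non-zero solution defined over $k$. Thus $\Psi$ is defined over $k$. Conjugating \eqref{fg} proves (1).

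\subsubsection*{Proof of Theorem \ref{product}: part (2)}

We must show that neither the special fibre nor a boundary component occurs in the divisor.

Scale $g$ so that its Fourier coefficients are $\fp$-integral and not all divisible by $\fp$. Since $\Pi$ is a unit of $\CR_{\BZ[\zeta]}$, the same is true of $f$. By Theorem \ref{fc}, both forms are defined over $O_{k,\fp}$, and neither vanishes identically on the special fibre, which is irreducible. So $\Psi$ has order zero along that fibre.

For the boundary we use the index of the leading Fourier--Jacobi coefficient; a general formula of this kind is in \cite{BZ}. After translation by an element of $\Sp_4(\BZ)$, a given boundary component of $\CM'$ is defined by $\ee(\tau_3/3)=0$. The translation replaces $w$ by another even function $w'$ on $L/3L$. Write the translated function as
$$\ee(\tau_3/3)^{\,n}\big(\phi(\tau_1,\tau_2)+O(\ee(\tau_3/3))\big),\qquad\phi\neq0.$$
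We need $n=0$. Invariance under $\Gamma(3)$ gives
$$\phi(\tau_1,\tau_2+3)=\phi(\tau_1,\tau_2),\qquad
\phi(\tau_1,\tau_2+3\tau_1)=\ee\big(-n(2\tau_2+3\tau_1)\big)\phi(\tau_1,\tau_2).$$
Hence, for fixed $\tau_1$, the divisor of $\phi$ on $\BC/(3\BZ+3\tau_1\BZ)$ has degree $6n$.

Let $(\tau_1,\tau_2)$ stay in a compact set, and let $\mathrm{Im}\,\tau_3\to\infty$. In the metric of the polarization, the length of the period $(0,1)$ tends to zero, while the periods not proportional to it have lengths bounded below. A self-adjoint endomorphism of bounded discriminant has bounded operator norm after subtracting an integer. It must therefore have $(0,1)$ as an eigenvector. So the only $H_s$ in the divisor which meet this region have $c=d=0$.

For such $s$ we have $\Delta(s)=b^2$, we may take $b>0$, and $H_s$ is given by $\tau_2=-(a\tau_1+e)/b$. The corresponding points of $\BC/(3\BZ+3\tau_1\BZ)$ are indexed by $(a,e)$ modulo $3b$. Since $3\mid b$ whenever $\nu_{b^2}\ne0$, we obtain
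$$6n=h\sum_{b>0}\nu_{b^2}\,b^2\sum_{a,e\bmod3}w'(a,0,0,0,e).$$
This is zero by \eqref{adm}.

\subsubsection*{Proof of Theorem \ref{product}: part (3)}

The function $\Psi$ is regular at $A$, so we may choose $f$ and $g$ over $k$ with $g(A)\ne0$. Substitute
$$X=Q_{11},\qquad U=Q_{22}/Q_{11},\qquad V=Q_{12}$$
in \eqref{fg}. All three series have bounded denominators, so they converge $\ell$-adically by \eqref{periods}. Denote the value of $\Pi$ by $\Pi(A)$. By Theorem \ref{fc}(3), we have $\Psi(A)=\Pi(A)^{h_1}$. Since $U\equiv V\equiv1\pmod\ell$,
$$\Pi(A)\equiv1+h_0(\ov\zeta-\zeta)\,Q_{11}\sum_{a+c=1}\epsilon(\lambda)\pmod{\ell\,Q_{11}}.$$
If $a+c=1$, then $x=a-c$ is odd and
$$b^2-4ac=x^2+b^2-1\ge0.$$
So every term of the sum is given by \eqref{eps}. For even $m$, the equation $x^2+b^2=m+1$ has $r_2(m+1)/2$ solutions with $x$ odd. It follows that
\begin{equation}\label{cong}
\Pi(A)\equiv1+h_0(\ov\zeta-\zeta)\,\xi(\nu)\,Q_{11}\pmod{\ell\,Q_{11}}.
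\end{equation}
If $\ell\nmid\xi(\nu)$, then $\Pi(A)$ is a non-trivial element of the torsion-free group $1+\ell\BZ_\ell[\zeta]$. Thus $\Psi(A)$ is not a root of unity. \qed

\section{Primitive divisors and split reductions}

In this section we prove Theorems \ref{main} and \ref{density}. Until the proof of Theorem \ref{density}, we fix $A$, $\ell$ and $D$ as in Theorem \ref{main}. We write $D\BQ^2=\{Dx^2:x\in\BQ\}$.

\subsection{Primitive divisors and split reductions}

Let $R$ be a square-free positive integer prime to $3$. Denote by $[m]$ the sequence which is $1$ at $m$ and $0$ elsewhere. For a positive multiple $n$ of $6R$, put
$$\nu^{(n)}:=\sum_{g\mid R}\mu(g)\,[Dn^2/g^2].$$
For $g\mid R$ we have $H_{gs}=H_s$ and $w(gs)=w(s)$. Also $w$ vanishes on $3L$. By M\"obius inversion, $Z(\nu^{(n)})$ is the {\em primitive divisor}
\begin{equation}\label{prim}
Z(\nu^{(n)})=\sum_{\substack{s\in L/\{\pm1\},\ \Delta(s)=Dn^2\\ s\notin rL\text{ for every prime }r\mid3R}}w(s)H_s.
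\end{equation}

Let $p\equiv1\pmod3$, and let $\fp$ be a prime of $k$ above $p$. Fix an isomorphism $\BC\simeq\ov\BQ_p$ inducing $\fp$. By (a), the surface $A$ is semistable at $p$. By (c), it extends to an $O_{k,\fp}$-point of $\CM'$. We say that $A$ {\em meets $H_s$ at $\fp$} if the reduction of this point lies in the Zariski closure of the image of $H_s$.

\begin{prop}\label{avoid}
Let $p\equiv1\pmod3$.
\begin{enumerate}[(1)]
\item If $A$ has good reduction at $p$ and meets $H_s$ at a prime above $p$, where $0\ne\Delta(s)\in D\BQ^2$, then $\delta_p\in D\BQ^2$.
\item There are a prime $r$ and an integer $j$ with the following property. If $s\notin rL$ and $\Delta(s)$ is a positive multiple of $r^j$, then $A$ does not meet $H_s$ at any prime above $p$.
\end{enumerate}
\end{prop}

Part (2) lets us avoid finitely many primes by making $n$ sufficiently divisible. The next result shows that the congruence \eqref{cong} remains useful however divisible $n$ has to be.

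\begin{prop}\label{choice}
Let $n_0$ be any positive multiple of $6R$. There is an admissible integral linear combination $\nu$ of the sequences $\nu^{(n)}$ with $n_0\mid n$ such that $\ell\nmid\xi(\nu)$.
\end{prop}

\subsection{Sums of two squares}

The conditions \eqref{adm} obey Hecke relations. The following lemma shows that the function $n\mapsto r_2(Dn^2+1)$ obeys no such relation modulo $\ell$.

\begin{lem}\label{squares}
Write $D=\alpha^2+\beta^2$ with $\beta\ne0$. Let $\kappa_1,\dots,\kappa_u$ be distinct positive integers, and let $p_1,p_2\ge7$ be distinct primes not dividing $\beta$. There is a positive integer $t$, prime to $p_1p_2$, such that
$$\ell\nmid r_2(D\kappa_1^2t^2+1),\qquad\quad \ell\mid r_2(D\kappa_i^2t^2+1)\quad(2\le i\le u).$$
\end{lem}

\begin{proof}
Consider the polynomials
$$T(v)=2v(\beta-\alpha D\kappa_1v),\qquad G_i(v)=D\kappa_i^2T(v)^2+1.$$
Expanding the right-hand side shows that
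$$G_1(v)=\left|1+\kappa_1\big(\alpha+\beta\sqrt{-1}\big)\big(T(v)+2\alpha v\sqrt{-1}\big)\right|^2\qquad(v\in\BZ).$$
So every value of $G_1$ is a sum of two squares. Each $G_i$ is separable: the roots of its derivative are rational, and $G_i$ is positive on $\BQ$. We also have
\begin{equation}\label{coprime}
\kappa_i^2G_1-\kappa_1^2G_i=\kappa_i^2-\kappa_1^2.
\end{equation}

For $2\le i\le u$, choose distinct odd primes $q_i\nmid p_1p_2(\kappa_i^2-\kappa_1^2)$ such that $G_i$ has a simple root modulo $q_i$. Restrict $v$ to a class modulo $q_i^{2\ell}$ on which $\ord_{q_i}G_i(v)=2\ell-1$. In the formula
$$r_2(n)=4\prod_{q^e\|n}\ \sum_{j=0}^e\Big(\frac{-4}{q}\Big)^j,$$
the factor at $q_i$ for $n=G_i(v)$ is then $2\ell$ or $0$. Thus $\ell\mid r_2(G_i(v))$. By \eqref{coprime}, $q_i\nmid G_1(v)$. Restrict $v$ further to classes modulo $p_1$ and $p_2$ on which $TG_1$ does not vanish. These exist because $TG_1$ has degree at most $6$ and linear coefficient $2\beta$.

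On the resulting arithmetic progression, $G_1$ has no fixed prime divisor. We have just checked this for the primes dividing the modulus, and for the others it follows from $G_1(0)=1$. As $\deg G_1\le4$, the value $G_1(v)$ is free of fourth powers for a positive proportion of $v$ in the progression. Indeed, for $1\le v\le x$ only primes $q\ll x$ need to be considered, and those exceeding $P$ remove $O(\sum_{P<q\ll x}(x/q^4+1))=O(x/P^3)+o(x)$ values. For such $v$, the number $r_2(G_1(v))$ is a product of positive integers at most $4$, and so is prime to $\ell$. Take $t=|T(v)|$.
\end{proof}

\subsection{Proofs of Propositions \ref{avoid}, \ref{choice} and Theorems \ref{main}, \ref{density}}

\subsubsection*{Proof of Proposition \ref{avoid}: good reduction}

Let $\pi$ be the Frobenius of $A_p$, and let $\ov A_p$ be the base change to $\ov\BF_p$. Since $p\equiv1\pmod3$, the endomorphism $\pi$ is the identity on $A_p[3]$. Hence every endomorphism of $\ov A_p$ is defined over $\BF_p$ by \cite{Si}. Also, the eigenvalues of $\pi$ are congruent to $1$ modulo $3$. In particular, $\sqrt p$ and $-\sqrt p$ cannot both be eigenvalues. As they are conjugate, neither is.

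We determine $L(\ov A_p)$ by Tate's theorem \cite{Ta}. If $\delta_p\ne0$, then the eigenvalues of $\pi$ are distinct, and $\End(\ov A_p)\otimes\BQ=\BQ[\pi]$. The space $L(\ov A_p)\otimes\BQ$ is the line spanned by $\pi+p/\pi$, whose discriminant is $\delta_p$.

If $\delta_p=0$, then $\beta_p=\beta_p'$ is an integer congruent to $2$ modulo $3$. So $A_p$ is isogenous to the square of an ordinary elliptic curve, and $\End(\ov A_p)\otimes\BQ=M_2(K)$ for an imaginary quadratic field $K$ in which $p$ splits. Thus $L(\ov A_p)$ has rank three. Over $\BQ_p$ the Rosati involution exchanges the two factors of $M_2(K)\otimes\BQ_p$, so the self-adjoint elements form a copy of $M_2(\BQ_p)$ with $\Delta=\mathrm{tr}^2-4\det$. This shows that $L(\ov A_p)$ is isotropic at $p$. Being definite and ternary, it is anisotropic at some finite prime by Hilbert reciprocity.

In both cases there is a prime $r\ne p$ at which $L(\ov A_p)$ is anisotropic. By compactness there is an integer $j$ such that
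\begin{equation}\label{aniso}
s\in L(\ov A_p),\quad r^j\mid\Delta(s)\quad\Longrightarrow\quad s\in rL(\ov A_p).
\end{equation}

Suppose that $A$ meets $H_s$ at $\fp$. The closure of $H_s$ is flat, so there is a surface $B$ on $H_s$, defined over a finite extension of $\BQ_p$, with the same reduction as $A$. Specialization gives an isometric embedding $L(B)\to L(\ov A_p)$. If $0\ne\Delta(s)\in D\BQ^2$, our description of $L(\ov A_p)$ shows that $\delta_p\in D\BQ^2$. This is (1).

An element of $L(B)$ is divisible by $r$ if and only if it acts on $B[r]$ as a scalar. Since $r\ne p$, this property is unchanged by specialization. So (2) follows from \eqref{aniso}.

\subsubsection*{Proof of Proposition \ref{avoid}: bad reduction}

Only (2) is at issue. The geometric special fibre of the semi-abelian model of $A$ is an extension
$$0\longrightarrow\BG_m\longrightarrow G\longrightarrow E\longrightarrow0$$
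of an elliptic curve, classified by a point $P\in E^\vee(\ov\BF_p)$. Let $n_P$ be the order of $P$. We take $r=2$ and $j=2\,\ord_2(n_P)+2$. An endomorphism of $G$ is determined by its actions on $\BG_m$ and $E$. For an integer $n'$, the pair of actions $(n',0)$ occurs if and only if $n'P=0$.

Suppose that $2^j\mid\Delta(s)$ and that $A$ meets $H_s$ at $\fp$. As before, there is a surface $B$ on $H_s$ whose semi-abelian model has special fibre $G$. Represent $s$ by an endomorphism of $B$. It acts on $G$, and its action on $\BG_m$ is an integral root of its quadratic polynomial. Hence both roots are integers, and they differ by $n$, where $\Delta(s)=n^2$. The action on $E$ is also one of the two roots. After subtracting an integer, we may assume that $s$ acts as $(n',0)$ with $n'\in\{0,\pm n\}$.

We have $n'P=0$ and $\ord_2(n')>\ord_2(n_P)$, so $(n'/2)P=0$. Thus $s$ is twice an endomorphism of $G$, and kills $G[2]$. Now $G[2]$ is identified, compatibly with endomorphisms, with a three-dimensional subspace of $B[2]$. The form $\langle sx,y\rangle$ given by the Weil pairing is alternating on the $2$-adic Tate module, and hence on $B[2]$. On $B[2]$ its radical has codimension at most one, so it vanishes. Therefore $s$ kills $B[2]$, and $s\in2L$. This proves (2). \qed

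\subsubsection*{Proof of Proposition \ref{choice}}

Let $\Lambda$ be the group generated by the $\nu^{(n)}$ with $n_0\mid n$. Its elements are supported on multiples of $36$. Fix a basis of $\CL$. The left-hand sides of \eqref{adm} then define a homomorphism $\varphi:\Lambda\to\BZ^J$ for some $J$, whose kernel consists of admissible sequences. By the theory of elementary divisors, there is $j\ge1$ with
\begin{equation}\label{sat}
\varphi(\Lambda)\cap\ell^j\BZ^J\subset\ell\,\varphi(\Lambda).
\end{equation}

For a prime $p\equiv1\pmod{144}$, the Hecke operator $T(p^2)$ preserves $\CL$. By \cite{Sh}, it replaces the coefficient $b(m)$ by
$$b(p^2m)+\Big(\frac mp\Big)p\,b(m)+p^3\,b(m/p^2).$$
The group $\CL/\ell^j\CL$ has only finitely many endomorphisms. So there are distinct primes $p_1,p_2\equiv1\pmod{144D\ell^j}$, larger than $Dn_0$, for which $T(p_1^2)$ and $T(p_2^2)$ agree on it. If $m$ is $D$ times a square and is prime to $p_1p_2$, then $(m/p_1)=(m/p_2)=1$. Therefore
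$$b(p_1^2m)\equiv b(p_2^2m),\qquad p_1^2m\equiv p_2^2m\pmod{\ell^j}$$
for all forms in $\CL$. It follows that for every positive integer $t$ prime to $p_1p_2$, the sequence
$$\nu':=\nu^{(p_1n_0t)}-\nu^{(p_2n_0t)}$$
satisfies $\varphi(\nu')\in\ell^j\BZ^J$.

The integers $p_in_0/g$, for $i=1,2$ and $g\mid R$, are distinct. Apply Lemma \ref{squares} to them, with $\kappa_1=p_1n_0$. For the resulting $t$,
$$\xi(\nu')\equiv\tfrac12\,r_2(Dp_1^2n_0^2t^2+1)\not\equiv0\pmod\ell.$$
By \eqref{sat}, we have $\varphi(\nu')=\ell\,\varphi(\nu'')$ for some $\nu''\in\Lambda$. Then $\nu=\nu'-\ell\nu''$ is admissible, and $\xi(\nu)\equiv\xi(\nu')\pmod\ell$. \qed

\subsubsection*{Proof of Theorem \ref{main}}

Let $S$ be the set of primes $p\equiv1\pmod3$ such that either $A$ has bad reduction at $p$, or $\delta_p\in D\BQ^2$. Suppose that $S$ is finite.

For each $p\in S$, take $r(p)$ and $j(p)$ as in Proposition \ref{avoid}(2). Let $R$ be the product of the distinct primes other than $3$ among the $r(p)$. Let $n_0$ be a positive multiple of $6R$ and of every $r(p)^{j(p)}$. Take $\nu$ from Proposition \ref{choice} and $\Psi$ from Theorem \ref{product}.

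By \eqref{prim}, each component of $Z(\nu)$ is of the form $H_s$, where $\Delta(s)=Dn^2$ with $n_0\mid n$, and $s\notin r(p)L$ for every $p\in S$. So $A$ meets no component of $Z(\nu)$ at any prime above any $p\equiv1\pmod3$. This follows from part (2) of Proposition \ref{avoid} if $p\in S$, and from part (1) if $p\notin S$. In particular, $A$ lies outside the support of $Z(\nu)$, and
$$u:=\Psi(A)\in k^\times.$$
By Theorem \ref{product}(2), $u$ is a unit at every prime of $k$ above a prime $p\equiv1\pmod3$.

Since $A\in\CM(\BQ)$, Theorem \ref{product}(1) gives $u\ov u=1$. Every remaining prime $\fp$ of $k$ is fixed by conjugation, so
$$2\,\ord_\fp(u)=\ord_\fp(u\ov u)=0.$$
Thus $u$ is a unit of $\BZ[\zeta]$, that is, a root of unity. This contradicts Theorem \ref{product}(3), since $\ell\nmid\xi(\nu)$. Hence $S$ is infinite. \qed

\subsubsection*{Proof of Theorem \ref{density}}

Let $\CM^w\to\CM_\BQ$ be the finite \'etale cover of degree six given by the choice of an odd theta characteristic. It is smooth, and it is geometrically irreducible because $\Gamma(3)$ maps onto $\Sp_4(\BF_2)\simeq S_6$. On a Jacobian, an odd theta characteristic is a Weierstrass point. So the curves $C_z$ make up a dense open subset of $\CM^w$ by Theorem \ref{ccr}. By smoothness, for every prime $p$, each non-empty open subset of $\CM^w(\BQ_p)$ contains the points given by some ball of parameters $z\in\BZ_p^4$. Condition (a) holds whenever $C_z$ is smooth.

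Let $E_p$ be the Tate curve over $\BQ_p$ with period $p^3$. Then $E_p[3]\simeq\BZ/3\BZ\times\mu_3$, and $-1$ gives a rational point of order two on $E_p$. The odd theta characteristics of a product of elliptic curves correspond to the points of order two on the two factors. Thus $E_5\times E_5$ gives a point of $\CM^w(\BQ_5)$. It is of Tate type, so (b) holds with $\ell=5$ on a ball in $\BZ_5^4$.

Let $E_0$ be the curve $x^3+y^3=1$. It has good reduction outside $3$, and $E_0[3]\simeq\BZ/3\BZ\times\mu_3$. For $p\equiv1\pmod3$, the surface $E_0\times E_p$ gives a point of $\CM^w(\BQ_p)$ of toric rank one. The toric rank is locally constant, since it is determined by the reduction of the point in the toroidal compactification. So condition (c) at $p$ holds on a ball in $\BZ_p^4$.

For large $p$ we can say more. Let $Y$ be the closed subscheme of affine $4$-space over $\BZ$ where the quintic defining $C_z$ has at most three distinct roots. Such quintics have codimension two, and the map $z\mapsto(I_{12},I_{18},I_{24},I_{30})$ is finite over $\BQ$. Hence $Y_\BQ$ has codimension two, and $\#Y(\BF_p)=O(p^2)$. If $z\bmod p$ is not in $Y(\BF_p)$, the reduction of $C_z$ has at most one node, so its Jacobian has toric rank at most one.

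Impose the ball at $5$, the balls at those $p\equiv1\pmod3$ below a sufficiently large bound, and the condition $z\bmod p\notin Y(\BF_p)$ at all larger $p\equiv1\pmod3$. By Ekedahl's sieve \cite{Ek}, which applies because $Y_\BQ$ has codimension two, the density of these $z\in\BZ^4$ is the product of the local densities. This product is positive.

Finally, the surjectivity of $\Gamma(3)\to S_6$ shows that the quintic has Galois group $S_5$ over $\BQ(z)$. By Hilbert's irreducibility theorem, it is separable with Galois group $S_5$ for all $z\in\BZ^4$ outside a set of density zero. For such $z$ the Jacobian is generic by Zarhin's theorem \cite{Zar}. \qed

\appendix

\section{Modular forms and moduli spaces}

In this appendix we state the results on Borcherds products and moduli spaces used above.

\subsection{Borcherds products}

Let $(N,\mathsf q)$ be an even lattice of signature $(2,3)$ with dual lattice $N^\vee$, and let $\rho_N$ be the Weil representation on $\BC[N^\vee/N]$.

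\begin{thm}[Borcherds {\cite[Theorem 3.1]{Bo2}}, McGraw \cite{McG}]\label{duality}
\leavevmode
\begin{enumerate}[(1)]
\item Let $c(n,\gamma)=c(n,-\gamma)$ be a finitely supported family of numbers, indexed by $\gamma\in N^\vee/N$ and $n\in\mathsf q(\gamma)+\BZ$ with $n\le0$. These are the coefficients of non-positive index of a weakly holomorphic form of weight $-1/2$ for $\rho_N$ if and only if $\sum c(n,\gamma)b(-n,\gamma)=0$ for the coefficients $b$ of every holomorphic form of weight $5/2$ for the dual of $\rho_N$.
\item The spaces of holomorphic forms of a given weight, for $\rho_N$ and for its dual, have bases with integral Fourier coefficients.
\end{enumerate}
\end{thm}

\begin{thm}[Borcherds {\cite[Theorem 13.3]{Bo1}}; see also {\cite[Theorem 3.22]{Br}}]\label{borcherds}
Let $F$ be weakly holomorphic of weight $-1/2$ for $\rho_N$, with integral coefficients $c(n,\gamma)$ and $c(0,0)=0$. There is a meromorphic function $\Phi$ on the symmetric domain of $N$, invariant up to a unitary character under the isometries which preserve the domain and act trivially on $N^\vee/N$, whose divisor is
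$$\sum_{s\in N^\vee/\{\pm1\},\ \mathsf q(s)<0}c(\mathsf q(s),s)\,s^\perp.$$
Let $z\in N$ be primitive and isotropic, let $z'\in N^\vee$ satisfy $(z,z')=1$, and put $K=N\cap z^\perp\cap z'^\perp$. For each Weyl chamber $W$, there are a constant $C\ne0$ and a real vector $\rho$ such that
$$\Phi(Z)=C\,\ee((\rho,Z))\prod_{\substack{\lambda\in K^\vee\\(\lambda,W)>0}}\ \prod_\delta
\big(1-\ee((\lambda,Z)+(\delta,z'))\big)^{c(\mathsf q(\lambda),\delta)}$$
for $Z\in K\otimes\BC$ whose imaginary part lies in $W$ and has large norm. Here $\delta$ runs over the classes in $N^\vee/N$ of the vectors whose restriction to $N\cap z^\perp$ is $\lambda$. The Weyl chambers are cut out of the positive cone by the hyperplanes $\lambda^\perp$, for those $\lambda$ of negative norm which have a non-zero exponent.
\end{thm}

\subsection{Moduli spaces of level three}

\begin{thm}[Faltings--Chai {\cite[Chapters III--V]{FC}}]\label{fc}
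\leavevmode
\begin{enumerate}[(1)]
\item Over $\BZ[1/3,\zeta]$, the scheme $\CM$ has a smooth proper toroidal compactification with geometrically irreducible fibres. The boundary is a relative divisor with normal crossings, and the universal surface extends to a semi-abelian scheme. The variety $\CM_k$ is open in the projective spectrum of the ring of modular forms over $k$.
\item Modular forms of level $3$ over $\BC$ are spanned by forms over $\BQ$. A form over $k$ has Fourier coefficients in $k$ with bounded denominators, and $\Gal(k/\BQ)$ acts on it through these coefficients. For $\fp\nmid3$, the form is defined over $O_{k,\fp}$ if and only if its coefficients are $\fp$-integral. It then vanishes on the special fibre if and only if they all lie in $\fp$.
\item Let $B$ be a surface with split totally toric reduction over an $\ell$-adic field, where $\ell\ne3$, marked by $\mu_3^2$ and a symmetric matrix $(Q_{ij})$ of cube roots of its periods. The value of a modular form at $B$, with respect to the canonical differentials of $\BG_m^2$, is obtained from its Fourier expansion by substituting $Q_{11},Q_{12},Q_{22}$ for $\ee(\tau_1/3),\ee(\tau_2/3),\ee(\tau_3/3)$. The $Q_{ij}$ are local analytic coordinates on $\CM$ at $B$.
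\end{enumerate}
\end{thm}

\begin{thm}[Calegari--Chidambaram--Roberts {\cite[\S1.2 and \S3]{CCR}}]\label{ccr}
There are forms $I_{12},I_{18},I_{24},I_{30}\in\BZ[z_1,\dots,z_4]$, of the indicated degrees, with the following property. The complement in $\BP^3_\BQ$ of the discriminant locus of $C_z$ is the moduli space of genus two curves with a Weierstrass point and a marking of the Jacobian, and $C_z$ is the universal curve. Up to a linear change of variables over $\ov\BQ$, the $I_j$ are basic invariants of the reflection group $\BZ/3\BZ\times\Sp_4(\BF_3)$. In particular, they have no common zero in $\BP^3(\ov\BQ)$.
\end{thm}

\begin{thebibliography}{99}

\bibitem{Ac} J. Achter, {\em Explicit bounds for split reductions of simple abelian varieties}, J. Th\'eor. Nombres Bordeaux 24 (2012), 41--55.

\bibitem{AH} J. Achter and E. Howe, {\em Split abelian surfaces over finite fields and reductions of genus-2 curves}, Algebra Number Theory 11 (2017), 39--76.

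\bibitem{BW} C. Birkenhake and H. Wilhelm, {\em Humbert surfaces and the Kummer plane}, Trans. Amer. Math. Soc. 355 (2003), 1819--1841.

\bibitem{Bo1} R. Borcherds, {\em Automorphic forms with singularities on Grassmannians}, Invent. Math. 132 (1998), 491--562.

\bibitem{Bo2} R. Borcherds, {\em The Gross--Kohnen--Zagier theorem in higher dimensions}, Duke Math. J. 97 (1999), 219--233.

\bibitem{Br} J. Bruinier, {\em Borcherds products on $\mathrm O(2,l)$ and Chern classes of Heegner divisors}, Lecture Notes in Math. 1780, Springer, 2002.

\bibitem{BO} J. Bruinier and K. Ono, {\em Heegner divisors, $L$-functions and harmonic weak Maass forms}, Ann. of Math. 172 (2010), 2135--2181.

\bibitem{BY} J. Bruinier and T. Yang, {\em Twisted Borcherds products on Hilbert modular surfaces and their CM values}, Amer. J. Math. 129 (2007), 807--841.

\bibitem{BZ} J. Bruinier and S. Zemel, {\em Special cycles on toroidal compactifications of orthogonal Shimura varieties}, Math. Ann. 384 (2022).

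\bibitem{CCR} F. Calegari, S. Chidambaram and D. Roberts, {\em Abelian surfaces with fixed $3$-torsion}, arXiv:2003.00604.

\bibitem{Cha} F. Charles, {\em Exceptional isogenies between reductions of pairs of elliptic curves}, Duke Math. J. 167 (2018), 2039--2072.

\bibitem{Chv} N. Chavdarov, {\em The generic irreducibility of the numerator of the zeta function in a family of curves with large monodromy}, Duke Math. J. 87 (1997), 151--180.

\bibitem{Ek} T. Ekedahl, {\em An infinite version of the Chinese remainder theorem}, Comment. Math. Univ. St. Paul. 40 (1991), 53--59.

\bibitem{El} N. Elkies, {\em The existence of infinitely many supersingular primes for every elliptic curve over $\BQ$}, Invent. Math. 89 (1987), 561--567.

\bibitem{FC} G. Faltings and C.-L. Chai, {\em Degeneration of abelian varieties}, Springer, 1990.

\bibitem{McG} W. McGraw, {\em The rationality of vector valued modular forms associated with the Weil representation}, Math. Ann. 326 (2003), 105--122.

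\bibitem{SSTT} A. N. Shankar, A. Shankar, Y. Tang and S. Tayou, {\em Exceptional jumps of Picard ranks of reductions of K3 surfaces over number fields}, Forum Math. Pi 10 (2022), e21.

\bibitem{ST} A. N. Shankar and Y. Tang, {\em Exceptional splitting of reductions of abelian surfaces}, Duke Math. J. 169 (2020), 397--434.

\bibitem{Sh} G. Shimura, {\em On modular forms of half integral weight}, Ann. of Math. 97 (1973), 440--481.

\bibitem{Si} A. Silverberg, {\em Fields of definition for homomorphisms of abelian varieties}, J. Pure Appl. Algebra 77 (1992), 253--262.

\bibitem{Ta} J. Tate, {\em Endomorphisms of abelian varieties over finite fields}, Invent. Math. 2 (1966), 134--144.

\bibitem{Tay} S. Tayou, {\em Picard rank jumps for K3 surfaces with bad reduction}, arXiv:2203.09559.

\bibitem{W1} T. Wang, {\em Distribution of primes of split reductions for abelian surfaces}, arXiv:2205.15199.

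\bibitem{W2} T. Wang, {\em Prescribed complex multiplication in reductions of elliptic curves}, arXiv:2608.17639.

\bibitem{Za} D. Zagier, {\em Traces of singular moduli}, in: Motives, polylogarithms and Hodge theory, Part I, International Press, 2002, 211--244.

\bibitem{Zar} Yu. Zarhin, {\em Hyperelliptic Jacobians without complex multiplication}, Math. Res. Lett. 7 (2000), 123--132.

\bibitem{Zy} D. Zywina, {\em The splitting of reductions of an abelian variety}, Int. Math. Res. Not. (2014), 5042--5083.

\end{thebibliography}
\end{document}
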